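\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\TT}{\mathfrak{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\reff}{R_{\mathrm{eff}}}

\title[The ant down to the critical dimension]{Scaling limit for the ant in the labyrinth: a sharp criterion, and the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ben Arous, Cabezas and Fribergh gave four conditions under which the simple random walk on a large critical graph converges to the Brownian motion on the integrated super-Brownian excursion (ISE). We show that one finite-dimensional condition on effective resistances and positions already gives convergence in measure. Under this condition, we find a necessary and sufficient criterion for uniform convergence.

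We apply the result to the trace of a critical branching random walk, for which the scaling limit was known for $d>14$ under an exponential moment assumption. We obtain it, assuming only a finite variance, for every $d\geq 8$, that is, in all the dimensions where the ISE is a tree. The time scale is of order $n^{3/2}$ for $d\geq 9$, and it is $n^{3/2}(\log n)^{-1+o(1)}$ for $d=8$.
\end{abstract}

\maketitle

\section{Introduction}

The ``ant in the labyrinth'' is de Gennes' name for the simple random walk on a large critical cluster. In high dimensions such clusters resemble trees, and the walk should have a universal scaling limit: the Brownian motion on the ISE, denoted $B^{ISE}$, which was constructed by Croydon~\cite{C09}.

Ben Arous, Cabezas and Fribergh~\cite{BCF1} proved this convergence under four conditions, $(S)$, $(G)$, $(V)$ and $(R)$. These concern a skeleton made of cut-points, its geometry, the volume and the resistance. They verified them for the trace of a critical branching random walk with $d>14$ in~\cite{BCF2}, and treated spread-out lattice trees in~\cite{BCF3}. Croydon~\cite{C18} showed that Gromov-Hausdorff-Prokhorov convergence in the resistance metric is sufficient. This has recently led to the scaling limit for high-dimensional percolation, through the work of Blanc-Renaudie and Hutchcroft~\cite{BH} and of Cabezas, Croydon and Fribergh~\cite{CCF}.

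Both general theorems need intrinsic control of \emph{every} vertex of the graph. We show that control of \emph{typical} vertices identifies the limit, and we determine exactly what must be added to get uniform convergence. We then use this to settle the case of branching random walks down to the critical dimension $d=8$, where the conditions of~\cite{BCF1} fail.

\subsection{Presentation of the main theorem}

Let $G_n$ be a random finite connected graph with a root $V_0$ and a map $\phi_n:V(G_n)\to\R^d$, which gives the rescaled positions of the vertices. Fix constants $r_n>0$ and set
\[
R_n=r_n^{-1}\reff,\qquad a_n=r_n|E(G_n)|,\qquad \pi_n(x)=\frac{\deg(x)}{2|E(G_n)|},
\]
where $\reff$ is the effective resistance in $G_n$. Given $G_n$, let $V_1,V_2,\dots$ be i.i.d.\ with law $\pi_n$. Let $X$ be the simple random walk on $G_n$ started at $V_0$.

The limiting spatial tree $(\TT,d_\TT,\lambda,\phi)$ is recalled in Section~\ref{s:ise}. We write $U_0$ for its root and $U_1,U_2,\dots$ for i.i.d.\ points with law $\lambda$.

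\subsubsection{Condition $(F)$: finite-dimensional convergence}
For every $K$, the array $(R_n(V_i,V_j),\phi_n(V_i))_{0\le i,j\le K}$ converges in law to $(d_\TT(U_i,U_j),\phi(U_i))_{0\le i,j\le K}$.

\subsubsection{Condition $(C)$: the bad set has small capacity}
Let $h_{n,K}$ be the function that equals $\phi_n$ on $\{V_0,\dots,V_K\}$ and is harmonic elsewhere. Put $\DD_{n,K,\epsilon}=\{x:|\phi_n(x)-h_{n,K}(x)|>\epsilon\}$. The condition is that, for all $\epsilon,M>0$,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\PP\bigl[R_n(V_0,\DD_{n,K,\epsilon})\le M\bigr]=0,
\]
where the resistance to the empty set is infinite.

\subsubsection{Condition $(P)$: long paths meet the bulk}
Put
\[
H_{n,K,\epsilon}=\{x:\ R_n(x,V_i)+|\phi_n(x)-\phi_n(V_i)|\le\epsilon\text{ for some }0\le i\le K\}.
\]
A path $x_0,\dots,x_l$ is \emph{stray} if $x_1,\dots,x_l\notin H_{n,K,\epsilon}$ and $|\phi_n(x_l)-\phi_n(x_0)|>\epsilon$. The condition is that, for all $\epsilon>0$,
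\[
\lim_{K\to\infty}\limsup_{n\to\infty}\PP[\text{there is a stray path}]=0.
\]

\subsection{Main results}

All convergences in law are annealed.

\begin{theorem}\label{t:abstract}
Assume $(F)$ and set $Z^n_t=\phi_n(X_{\lfloor ta_n\rfloor})$.
\begin{enumerate}
\item $Z^n$ converges in law to $B^{ISE}$ for the topology of convergence in measure on compact time intervals.
\item The convergence holds for the topology of uniform convergence on compact sets if and only if $(C)$ holds.
\item Condition $(P)$ implies $(C)$.
\end{enumerate}
\end{theorem}

For the application, let $\mu$ be an offspring distribution with mean $1$ and variance $\sigma^2\in(0,\infty)$. Let $T_n$ be a $\mu$-Galton-Watson tree conditioned to have $n$ vertices, where $n$ ranges over the values for which this is possible. Give its edges i.i.d.\ simple random walk steps in $\Z^d$. The position $S(v)$ of a vertex $v$ is the sum of the steps between the root and $v$. The \emph{trace} is the subgraph of $\Z^d$ formed by the images of the edges, without multiplicities.

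\begin{theorem}\label{t:brw}
Let $d\ge8$ and let $X$ be the simple random walk on the trace of $T_n$, started at $0$. There are a constant $\nu>0$ and a slowly varying function $\rho$ such that, with $b_n=2\nu\sigma^{-1}\rho(\sqrt n)\,n^{3/2}$,
\[
\Bigl(\sqrt{\sigma d/2}\;n^{-1/4}X_{\lfloor tb_n\rfloor}\Bigr)_{t\ge0}\longrightarrow (B^{ISE}_t)_{t\geq 0}
\]
in law, uniformly on compact sets. If $d\ge9$, then $\rho$ has a positive finite limit. If $d=8$, then
\[
\rho(k)=(\log k)^{-1+o(1)}.
\]
\end{theorem}

\subsection{Discussing the results}

\subsubsection{Relation with earlier invariance principles}
Theorem~\ref{t:abstract} contains the main theorem of~\cite{BCF1}, see Remark~\ref{r:contains}. It involves no cut-points, no graph distance and no lower bound on the volume of balls.

To compare the conditions, attach to the root of the trace a path with $r_n\log n$ edges, on which $\phi_n$ is constant. Then $(F)$ and $(P)$ still hold, whereas $(S)$ and Gromov-Hausdorff convergence fail. If instead $\phi_n$ moves by a unit distance at constant speed along this path, then $(P)$ fails and $(C)$ holds. If it does so along a path with only $r_n$ edges, then $(F)$ holds and $(C)$ fails.

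Our proof applies Croydon's theorem to a subset that carries most of the mass. This idea comes from Athreya, L\"ohr and Winter~\cite{ALW}, who proved finite-dimensional convergence of walks on trees under Gromov-weak convergence. The main new point in Theorem~\ref{t:abstract} is the equivalence in part (2).

\subsubsection{The role of dimension eight}
The ISE is a tree exactly when $d\ge 8$. For $d=8$ our proof shows that the resistance between typical vertices of the trace is $\sqrt n(\log n)^{-1+o(1)}$. Hence conditions $(G)$ and $(R)$ of~\cite{BCF1} cannot both hold.

For oriented branching random walks, J\'arai and Nachmias~\cite{JN} proved that the resistance is sublinear below the critical dimension. J\'arai and Mata L\'opez~\cite{JM} proved an upper bound with an unspecified power of the logarithm at the critical dimension. The analogous problem for the trace of a single walk in $\Z^4$ was studied by Shiraishi~\cite{Sh} and by Croydon and Shiraishi~\cite{CS}.

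Our analysis uses a non-intersection probability $\theta(k)$ in $\Z^8$. Baran~\cite{Ba} proved that a closely related probability has order $1/\log k$, in analogy with Lawler's estimate in $\Z^4$. We need the exact constant, and we derive it in Lemma~\ref{l:thetasharp}. The decomposition at a first intersection goes back to Lawler~\cite{La}. A comparison between successive scales, of a similar kind to ours, is used for the uniform spanning forest in~\cite{LLP}.

\subsubsection{What remains open}
We do not determine the factor $(\log k)^{o(1)}$ when $d=8$. We prove nothing about the trace for $d\le7$, where the ISE has loops.

\subsection{Notations}
Constants $c,C$ are positive and finite and may change from line to line. We write $p_t(x)\le Ct^{-d/2}$ for the transition probabilities of simple random walk on $\Z^d$. For a sequence $f$ we set $\bar f(k)=k^{-1}\sum_{0\le h<k}f(h)$. We use freely Karamata's theorem and Potter's bounds~\cite{BGT}, and basic electrical network theory~\cite{LP}. A glossary is given at the end.

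\section{The Brownian motion on the ISE}\label{s:ise}

The continuum random tree $(\TT,d_\TT)$ is the compact real tree coded by a normalized Brownian excursion. We write $[t]$ for the point coded by $t\in[0,1]$. The image $\lambda$ of Lebesgue measure has full support and no atoms. Given $\TT$, the embedding $\phi:\TT\to\R^d$ is the continuous centred Gaussian field with $\phi(U_0)=0$ and $\mathrm{Cov}(\phi(x),\phi(y))=d_\TT(U_0,x\wedge y)\,\mathrm{Id}$. For $d\ge8$, the map $\phi$ is almost surely injective \cite[Proposition 3.5]{C09}.

A compact resistance metric space with resistance form $\mathcal E$, equipped with a finite measure $\beta$ of full support, carries the Markov process whose Dirichlet form is $\frac12\mathcal E$ on $L^2(\beta)$. For $(\TT,d_\TT,\lambda)$, this process started at $U_0$ is continuous and is denoted $B^{CRT}$. We set $B^{ISE}=\phi(B^{CRT})$.

We use the following special case of \cite[Theorem 1.2 and Section 7]{C18}.

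\begin{theorem}[Croydon]\label{t:croydon}
Fix a realization of $\TT$. Let $(H_n,R_n)$ be finite resistance metric spaces with measures $\beta_n$ of full support and roots $o_n$. Let $Y^n$ be the associated processes, started at $o_n$. Suppose that maps $\psi_n:H_n\to\TT$ satisfy
\[
\sup_{x,y}|R_n(x,y)-d_\TT(\psi_nx,\psi_ny)|\to0,\qquad \psi_n(o_n)\to U_0,\qquad \beta_n\circ\psi_n^{-1}\to\lambda .
\]
Then $\psi_n(Y^n)$ converges in law to $B^{CRT}$, uniformly on compact sets.
\end{theorem}

\section{Proof of the abstract theorem}

In this section $(F)$ is assumed. A quantity is \emph{negligible} if it tends to $0$ in probability as $n\to\infty$ and then $K\to\infty$.

\subsection{The walk seen on the bulk of the graph}

\begin{lemma}\label{l:bulk}
There are a coupling, sequences $K_n\to\infty$ and $\epsilon_n\to0$, and maps $\psi_n$ from $H_n:=H_{n,K_n,\epsilon_n}$ to $\TT$ such that, in probability,
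\[
\sup_{x,y\in H_n}|R_n(x,y)-d_\TT(\psi_nx,\psi_ny)|+\sup_{x\in H_n}|\phi_n(x)-\phi(\psi_nx)|\to0,
\]
$\psi_n(V_i)\to U_i$ for each $i$, and $\pi_n|_{H_n}\circ\psi_n^{-1}\to\lambda$. In particular $\pi_n(H_n)\to1$. Under $(P)$ we can also arrange that, with probability tending to $1$, there is no stray path for $(K_n,\epsilon_n)$.
\end{lemma}

\begin{proof}
By Skorohod's theorem we may assume that the infinite arrays in $(F)$ converge almost surely, entry by entry. Fix $K$ and $\epsilon$. Assign each $x\in H_{n,K,\epsilon}$ to the least index $i$ that witnesses its membership, and map $x$ to $U_i$. The two suprema then add up to at most $3\epsilon+o(1)$.

This defines $K+1$ cells in $G_n$. Define $K+1$ cells in $\TT$ by the same rule. The masses of the cells are approximated, within $O(N^{-1/2})$ in probability, by the frequencies with which they contain $V_{K+1},\dots,V_{K+N}$, respectively $U_{K+1},\dots,U_{K+N}$. For $\epsilon$ outside a countable set, the frequencies in $G_n$ converge to those in $\TT$. Hence the masses of the cells converge in probability.

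The cells of $\TT$ have radius at most $\epsilon$. By compactness and continuity of $\phi$, they cover $\TT$ when $K$ is large. We now take $\epsilon\to0$, choose $K=K(\epsilon)$ large (large enough for $(P)$ as well, if it holds), and diagonalize.
\end{proof}

Let $\bar X_s$ be the last of $X_0,\dots,X_s$ that lies in $H_n$. A \emph{commute} is a trip from $V_0$ to $V_1$ and back.

\begin{lemma}\label{l:trace}
Fix $T>0$.
\begin{enumerate}
\item $(\phi_n(\bar X_{\lfloor ta_n\rfloor}))_{t\geq0}$ converges in law to $B^{ISE}$, uniformly on compact sets.
\item The number of $s\le Ta_n$ with $X_s\notin H_n$ is $o(a_n)$ in probability.
\item The number of commutes completed by time $Ta_n$ is tight.
\end{enumerate}
\end{lemma}

\begin{proof}
If $V_1\ne V_0$, then $a_nR_n(V_0,V_1)\ge1/(2\pi_n(V_1))$. Also $\EE[\pi_n(V_1)]=\PP[V_1=V_2]\to0$. Hence $a_n\to\infty$ in probability.

Give $X$ independent exponential holding times with mean $1/a_n$. By the law of large numbers, it makes $(t+o(1))a_n$ jumps by time $t$, locally uniformly in $t$. The resulting process is the one associated with $(V(G_n),R_n,\pi_n)$. Deleting the time spent outside $H_n$ gives the process $Y^n$ associated with $(H_n,R_n,\pi_n|_{H_n})$, since taking a trace preserves effective resistances. We apply Theorem~\ref{t:croydon} along subsequences on which Lemma~\ref{l:bulk} holds almost surely. It shows that $\psi_n(Y^n)\to B^{CRT}$.

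Since $U_0\ne U_1$ and $B^{CRT}$ is continuous, the number of commutes of $Y^n$ in a bounded time is tight. Restoring the deleted time only slows the process down, which proves (3).

The expected number of visits to $x$ in one commute is
\[
\deg(x)\reff(V_0,V_1)=2a_n\pi_n(x)R_n(V_0,V_1).
\]
Together with (3) and $\pi_n(H_n)\to1$, this gives (2). It also shows that the deleted time tends to $0$, which gives (1).
\end{proof}

\subsection{Proof of Theorem~\ref{t:abstract}}

Part (1) follows from Lemma~\ref{l:trace}(1) and (2). For part (2), we first show that
\begin{equation}\label{e:harm}
\max_{s\le Ta_n}|h_{n,K}(X_s)-\phi_n(\bar X_s)|\quad\text{is negligible.}
\end{equation}
Let $\tau(s)$ be the first time from $s$ on at which $X$ is in $\{V_0,\dots,V_K\}$. By Lemma~\ref{l:bulk}, $\max_{x\in H_n}\min_{i\le K}R_n(x,V_i)$ is negligible. By the commute time formula, so is $a_n^{-1}\max_{x\in H_n}E_x[\tau(0)]$. Apply this at the first visit to $H_n$ after each of the times $j\delta a_n$, $j\le T/\delta+1$. Using Lemma~\ref{l:trace}(2) and letting $\delta\to0$, we see that $\max_{s\le Ta_n}(\tau(s)-s)/a_n$ is negligible. By Lemma~\ref{l:trace}(1), so is
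\[
\Xi=\max_{s\le Ta_n}|\phi_n(X_{\tau(s)})-\phi_n(\bar X_s)|.
\]

Let $\mathcal F_s$ be generated by the environment, including the $V_i$, and by $X_0,\dots,X_s$. We have $\Xi\le2\max_{H_n}|\phi_n|$, and this bound is tight and $\mathcal F_0$-measurable. Hence $\EE[\Xi\mid\mathcal F_0]$ is negligible. Since $h_{n,K}(X_s)=\EE[\phi_n(X_{\tau(s)})\mid\mathcal F_s]$, the quantity in~\eqref{e:harm} is at most $\max_s\EE[\Xi\mid\mathcal F_s]$. Doob's inequality proves~\eqref{e:harm}.

\emph{Sufficiency of $(C)$.} Write $\DD=\DD_{n,K,\epsilon}$. A commute consists on average of $\deg(V_0)\reff(V_0,V_1)$ excursions from $V_0$. An excursion hits $\DD$ with probability $1/(\deg(V_0)\reff(V_0,\DD))$. By Wald's identity, $\DD$ is hit during the first $N$ commutes with probability at most $NR_n(V_0,V_1)/R_n(V_0,\DD)$. By $(C)$ and Lemma~\ref{l:trace}(3), the probability of hitting $\DD$ by time $Ta_n$ is negligible. As $\epsilon$ is arbitrary, \eqref{e:harm} gives
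\begin{equation}\label{e:close}
\max_{s\le Ta_n}|\phi_n(X_s)-\phi_n(\bar X_s)|\to0\quad\text{in probability.}
\end{equation}
Uniform convergence follows from Lemma~\ref{l:trace}(1).

\emph{Necessity of $(C)$.} Suppose that $Z^n$ converges uniformly. The limit is continuous, so Lemma~\ref{l:trace}(2) gives~\eqref{e:close}. By~\eqref{e:harm}, the probability of hitting $\DD$ by time $Ta_n$ is negligible for every $T$. On the event $R_n(V_0,\DD)\le M$, the expected hitting time of $\DD$ is at most $2Ma_n$. So on this event $\DD$ is hit by time $4Ma_n$ with probability at least $1/2$. This proves $(C)$.

Finally, if there is no stray path for $(K_n,\epsilon_n)$, the maximum in~\eqref{e:close} is at most $\epsilon_n$. Thus $(P)$ implies uniform convergence, and hence $(C)$. \qed

\begin{remark}\label{r:contains}
Assume the four conditions of~\cite{BCF1}. In the notation of that paper, take $r_n=\rho\sigma_d\sqrt n$ and $\phi_n(x)=x/(\sigma_\phi\sqrt{\sigma_d}\,n^{1/4})$.

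By $(S)$, for large $K$ every vertex is close to its projection on the $K$-skeleton, both in space and in graph distance, hence also in resistance. By $(G)$, $(R)$ and \cite[Section 5]{BCF1}, the embedded skeleton with its resistance metric converges to the subtree of $\TT$ spanned by $K$ points. By $(V)$, $|E(G_n)|\sim\nu n$ and the projection of $\pi_n$ is close to the normalized length measure of this subtree. That measure tends to $\lambda$ as $K\to\infty$ \cite{C09}.

So $(F)$ holds, and $H_{n,K,\epsilon}$ is the whole graph with high probability when $K$ is large. Thus $(P)$ holds, and we recover \cite[Theorem 1.1]{BCF1}.
\end{remark}

\section{The trace of a critical branching random walk}

From now on $d\ge8$. We state two resistance estimates, whose proofs are deferred to Sections~\ref{s:res} and~\ref{s:log}, and deduce Theorem~\ref{t:brw} from them.

\subsection{The spine}

Let $(s_j)_{j\in\Z}$ be a path, whose positions $(S_j)$ form a two-sided simple random walk with $S_0=0$. Independently for each $j$, join to $s_j$ the roots of $a$ \emph{left} and $b$ \emph{right} independent unconditioned branching random walks, with probability $\mu(a+b+1)$.

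The vertex $s_j$ together with these trees is \emph{block} $j$. Its set of positions is $B_j$. The set of positions of $s_j$ and its left trees is $B_j^-$. At each height $h\ge1$, a block has on average $\sigma^2$ vertices, of which $\sigma^2/2$ are on the left.

We recall the many-to-one formula. The expected sum, over the vertices of generation $h$ of a branching random walk, of a function of the marked tree equals its expectation for the following tree: blocks $0,\dots,h-1$, and an independent branching random walk rooted at the marked vertex $s_h$. In this tree, the vertices preceding $s_h$ in depth-first order are the $s_j$, $j<h$, and those of their left trees.

A pair $i<j$ is a \emph{loop}, of length $j-i$, if $B_i\cap B_j\ne\emptyset$. It \emph{covers} the integers in $(i,j]$. An integer $x\in(a,b]$ is a \emph{cut time of $[a,b]$} if no loop with both ends in $[a,b]$ covers it.

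Let $R(a,b)$ be the effective resistance between $S_a$ and $S_b$ in the trace of the path $s_a,\dots,s_b$ and of the blocks $a,\dots,b-1$. Then $R(a,b)\le b-a$, and $R(a,b)$ is at least the number of cut times of $[a,b]$. For $a\le x\le b$, Rayleigh's principle and the series law give
\begin{equation}\label{e:sub}
R(a,b)\le R(a,x)+R(x,b),\quad\text{with equality if $x$ is a cut time of $[a,b]$.}
\end{equation}
The two terms on the right are independent. We set
\[
m(k)=\EE[R(0,k)],\qquad \rho(k)=m(k)/k,
\]
rounding $k$ up if it is not an integer.

\begin{definition}
An interval $[a,b]$ is \emph{$(k,\eta)$-regular} if each subinterval of length $\eta k$ contains a cut time of $[a,b]$, and
\[
|R(a,x)-\rho(k)(x-a)|\le\eta\, m(k)
\]
for $x=b$ and for every cut time $x$ of $[a,b]$.
\end{definition}

\begin{proposition}\label{p:weak}
The function $\rho$ is slowly varying, and $R(0,k)/m(k)\to1$ in $L^2$. For fixed $M$ and $\eta$, the probability that $[0,L]$ is $(k,\eta)$-regular tends to $1$ as $k\to\infty$, uniformly in $k/M\le L\le Mk$. If $d\ge9$, then $\rho$ has a positive limit.
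\end{proposition}

\begin{proposition}\label{p:log}
If $d=8$, then $\rho(k)=(\log k)^{-1+o(1)}$.
\end{proposition}

\subsection{Resistance and volume in the conditioned tree}

Let $G_n$ be the trace of $T_n$. Set $r_n=2\sigma^{-1}\sqrt n\,\rho(\sqrt n)$ and $\phi_n(x)=\sqrt{\sigma d/2}\,n^{-1/4}x$. Let $d_n$ be the tree distance multiplied by $\sigma/(2\sqrt n)$, and let $v_0,\dots,v_{n-1}$ be the vertices in depth-first order. The convergence of discrete snakes states that, in law and uniformly in $s,t\in[0,1)$,
\begin{equation}\label{e:snake}
\bigl(d_n(v_{\lfloor ns\rfloor},v_{\lfloor nt\rfloor}),\ \phi_n(S(v_{\lfloor nt\rfloor}))\bigr)\to\bigl(d_\TT([s],[t]),\ \phi([t])\bigr).
\end{equation}
For finite variance see~\cite{Ma}; in $\R^d$, tightness holds coordinatewise and the marginals follow from the central limit theorem. Since $\phi$ is injective and $\TT$ is compact, for every $\eta>0$ we have, with probability tending to $1$,
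\begin{equation}\label{e:noloop}
S(v)\ne S(v')\quad\text{whenever the tree distance from $v$ to $v'$ is at least }\eta\sqrt n.
\end{equation}

Call a vertex $w$ of $T_n$, other than the root, a \emph{cut vertex} if no position in the subtree rooted at $w$ is shared by a vertex outside this subtree. The edge from $w$ to its parent is then mapped to a bridge of $G_n$.

\begin{lemma}\label{l:line}
Let $u$ be a uniform vertex of $T_n$ and let $\eta>0$. With probability tending to $1$, every segment of $d_n$-length $\eta$ of the ancestral line of $u$ contains a cut vertex, and
\[
|R_n(0,S(w))-d_n(v_0,w)|\le\eta
\]
for $w=u$ and for every cut vertex $w$ on this line.
\end{lemma}

\begin{proof}
Let $h$ be the generation of $u$. By~\eqref{e:snake} we may assume that $\epsilon\sqrt n\le h\le\sqrt n/\epsilon$. Describe $(T_n,u)$ by the many-to-one formula. Let $\mathcal A_h$ be the event that a given one of the intervals $[0,\lceil2h/3\rceil]$ and $[\lfloor h/3\rfloor,h-1]$ is not $(\sqrt n,\eta')$-regular.

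The blocks outside this interval contain $N\ge ch$ trees, except with probability $e^{-ch}$. An unconditioned tree has $n$ vertices with probability of order $n^{-3/2}$. By the local limit theorem for the stable law of index $1/2$, the total size of $N$ such trees takes any given value with probability at most $CN^{-2}$. Hence
\[
\PP[u\text{ is in generation }h,\ \mathcal A_h]\le C\sqrt n\,\bigl(h^{-2}\PP[\mathcal A_h]+e^{-ch}\bigr),
\]
where the last probability refers to the unconditioned spine. By Proposition~\ref{p:weak}, the sum over $h$ tends to $0$. So both intervals are regular with high probability.

By~\eqref{e:noloop}, a cut time of one of the intervals that is at distance at least $\eta'\sqrt n$ from its ends gives a cut vertex. This proves the density of cut vertices. Conversely, a cut vertex inside either interval gives a cut time of it.

If $s_x$ and $s_y$ are cut vertices with $x<y$, then $\reff(0,S_x)=R(0,x)$ and $\reff(S_x,S_y)=R(x,y)$, and these resistances add. Using a cut vertex in the overlap of the two intervals, we get the estimate for all cut vertices, with error $O(\eta')$. Finally, if $s_y$ is the last cut vertex with $y<h$, then
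\[
0\le\reff(0,S_h)-\reff(0,S_y)\le R(y,h-1)+1=O(\eta'r_n).\qedhere
\]
\end{proof}

For $i\geq1$, let $e_i$ be the image of the edge from $v_i$ to its parent. Let $I_i$ be the indicator that $e_i\notin\{e_1,\dots,e_{i-1}\}$. The next lemma is a version for edges of the law of large numbers of Le Gall and Lin~\cite{LL}.

\begin{lemma}\label{l:vol}
There is $\nu>0$ such that $\sup_{t<1}|n^{-1}\sum_{i\le nt}I_i-\nu t|\to0$ in probability.
\end{lemma}

\begin{proof}
Record, for each $v_i$, its number of children and the step from its parent. This is an i.i.d.\ sequence conditioned on an event of probability at least $cn^{-3/2}$.

Fix $M$ and $l$, and take $i>M$. Let $v_j$ be the earliest ancestor of $v_i$ with $j\ge i-M$, allowing $j=i$. The terms with indices in $[i-M,i]$ determine $j$, as well as the genealogy and relative positions of $v_j,\dots,v_i$. Let $I_i^M$ be the indicator that $e_i\notin\{e_j,\dots,e_{i-1}\}$. Let $J_i^{M,l}$ be the indicator that $v_i$ is within distance $l$ of $v_j$. Then
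\[
0\le I_i^M-I_i\le J_i^{M,l}+\mathbf 1\{e_i=e_{i'}\text{ for some $v_{i'}$ at distance at least $l$ from }v_i\}.
\]

Both $I^M$ and $J^{M,l}$ are functions of a bounded window of the sequence. By Hoeffding's inequality, their partial sums obey the law of large numbers with exponentially small error probabilities, and this survives the conditioning. As $M\to\infty$, the unconditioned mean of $I^M$ decreases to a limit $\nu$. The mean of $J^{M,l}$ tends to $0$, because ancestors correspond to the weak records of the reversed \L ukasiewicz walk, which is centred.

By \cite{DJ}, $T_n$ has on average at most $Cnz$ pairs of vertices at distance $z$. Such a pair satisfies $e_i=e_{i'}$ with probability at most $Cz^{-d/2}$. So the sum over $i$ of the last indicator above has mean at most $Cnl^{2-d/2}$. Letting $M$ and then $l$ tend to infinity proves the convergence.

The same count shows that the mean number of pairs with $e_i=e_{i'}$ is at most $Cn$. By the Cauchy-Schwarz inequality, $|E(G_n)|\ge cn$ with probability at least $1/2$. Hence $\nu>0$.
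\end{proof}

\subsection{Proof of Theorem~\ref{t:brw}}

Lemma~\ref{l:vol} gives $a_n/b_n\to1$ in probability. In view of Theorem~\ref{t:abstract} and Propositions~\ref{p:weak} and~\ref{p:log}, it remains to check $(F)$ and $(P)$.

\emph{Condition $(F)$.} To sample $V_a$, choose $i$ uniformly among the indices with $I_i=1$, set $u_a=v_i$, and let $V_a$ be a uniform endpoint of $e_i$. Put $u_0=v_0$. By Lemma~\ref{l:vol}, these indices divided by $n$ are asymptotically i.i.d.\ uniform and independent of the spatial tree. With high probability the law of $u_a$ has density at most $2/\nu$ with respect to the uniform law, so Lemma~\ref{l:line} applies to $u_a$. By~\eqref{e:snake}, it suffices to show that, in probability,
\begin{equation}\label{e:two}
R_n(S(u_a),S(u_b))-d_n(u_a,u_b)\to0.
\end{equation}

For $a=0$ this is Lemma~\ref{l:line}. Otherwise, choose cut vertices within $d_n$-distance $O(\eta)$ of the branch point $u_a\wedge u_b$: one, $x$, on the branch towards $u_a$; one, $y$, on the branch towards $u_b$; and one, $z$, on the branch towards the root. Identifying vertices with their positions, we have
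\begin{gather*}
R_n(u_a,u_b)=R_n(u_a,x)+R_n(x,y)+R_n(y,u_b),\\
R_n(u_a,x)=R_n(0,u_a)-R_n(0,x),\qquad R_n(y,u_b)=R_n(0,u_b)-R_n(0,y),\\
R_n(x,y)\le R_n(z,x)+R_n(z,y)=R_n(0,x)+R_n(0,y)-2R_n(0,z).
\end{gather*}
Lemma~\ref{l:line} now gives~\eqref{e:two}.

\emph{Condition $(P)$.} Fix $\epsilon$. By~\eqref{e:snake}, we can choose $\eta<\epsilon/20$ and then $K$ so that the following holds with probability close to $1$. Vertices within $d_n$-distance $20\eta$ have rescaled positions within $\epsilon/2$, and $u_0,\dots,u_K$ are $\eta$-dense in $T_n$.

Consider the cut vertices $w$ that lie on the ancestral line of some $u_a$, $a\le K$, at $d_n$-distance at least $3\eta$ from both of its ends. Within distance $3\eta$ of such a $w$, there are a marked vertex $u_b$ that descends from $w$ and a marked vertex $u_c$ that does not. Since $S(w)$ separates their positions, \eqref{e:two} gives $R_n(w,u_b)\le R_n(u_c,u_b)\le6\eta+o(1)$. Hence both ends of the bridge associated with $w$ are in $H_{n,K,\epsilon}$.

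A path in $T_n$ of $d_n$-length $20\eta$ contains a segment of length $9\eta$ of one of these ancestral lines. By Lemma~\ref{l:line}, it therefore contains one of the edges just considered. So deleting the corresponding bridges cuts $G_n$ into pieces of $\phi_n$-diameter at most $\epsilon$. A stray path cannot use any of these bridges, so there is no stray path. \qed

\section{Resistance estimates along the spine}\label{s:res}

\subsection{The probability of a loop}

Let $B_0^*$ be the range of an independent unconditioned branching random walk rooted at $s_0$. Define
\[
\GG_k=\Bigl\{\bigcup_{a=1}^kB^-_{-a}\cap\Bigl(B_0^*\cup\bigcup_{b=1}^kB_b\Bigr)=\emptyset,\quad 0\notin\bigcup_{b=1}^kB_b^-\Bigr\},\qquad\theta(k)=\PP[\GG_k],
\]
with $\GG_0$ the whole space. Put $\delta(D)=\bar\theta(D)$ if $d=8$, and $\delta(D)=D^{4-d/2}$ if $d\ge9$. Both $\theta$ and $\delta$ are non-increasing.

\begin{lemma}\label{l:loop}
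Let $B,B'$ be the ranges of two blocks, or of unconditioned branching random walks, rooted at the origin. If $B$, $B'$ and $S_D$ are independent, then
\[
\sup_x\PP[B\cap(B'+S_D+x)\ne\emptyset]\le C\delta(D)D^{-2}.
\]
\end{lemma}

\begin{proof}
For $d\ge9$, the expected number of pairs of vertices with equal positions is at most $C\sum_{h,h'\ge0}(D+h+h')^{-d/2}\le CD^{2-d/2}$.

Let $d=8$. If the ranges meet, let $u$ be the first vertex of the first block, in depth-first order, whose position is in the range of the second. Let $v$ be the first vertex of the second block at this position. We call $(u,v)$ the \emph{first pair}. Let $h,h'$ be the heights of $u,v$, and let $w=\lfloor\min(h,h',D)/2\rfloor$.

Apply the many-to-one formula to $u$ and $v$. The $w$ nearest ancestors of $u$ and of $v$, their blocks, and the subtree of $v$ must satisfy a copy of the event $\GG_w$. This copy is independent of the remaining $D+h+h'-2w$ steps between $u$ and $v$. Hence
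\begin{equation}\label{e:first}
\PP[\text{the first pair has heights }h,h']\le C\,\theta(w)\,(D+h+h')^{-4}.
\end{equation}
The sum over $h,h'$ is at most
\[
C\sum_{h\ge0}\theta(\lfloor\min(h,D)/2\rfloor)(D+h)^{-3}\le C\bar\theta(D)D^{-2}.\qedhere
\]
\end{proof}

Let $D=j-i$. Suppose that $Y\ge0$ involves neither the blocks $i$ and $j$, nor some fixed set of at least $cD$ of the steps between them. Conditioning on all other variables, and using $\delta(cD)\le C\delta(D)$, we get
\begin{equation}\label{e:bk}
\EE[Y;\ (i,j)\text{ is a loop}]\le C\,\EE[Y]\,\delta(D)D^{-2}.
\end{equation}

\subsection{Slow variation and cut times}

\begin{lemma}\label{l:taub}
Let $f\geq0$ be non-increasing. If $\bar f(k)=k^{-o(1)}$ and $f(k)-f(2k)=o(\bar f(k))$, then $f$ is slowly varying.
\end{lemma}

\begin{proof}
Put $x_l=f(2^l)/\bar f(2^l)\le1$. Since $\bar f(2k)\le\frac12(\bar f(k)+f(k))$, we have
\[
x_{l+1}\ge \frac{2x_l}{1+x_l}-o(1).
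\]
If $x_l\to0$, then $\bar f(2^l)\leq 2^{-l+o(l)}$, which is excluded. So $\limsup x_l>0$, and the recursion forces $x_l\to1$. Then $f(2^{l+1})/f(2^l)\to1$, and we conclude by monotonicity.
\end{proof}

\begin{lemma}\label{l:theta}
If $d=8$, then $\theta$ is slowly varying and tends to $0$. In particular $\delta\sim\theta$.
\end{lemma}

\begin{proof}
Condition on the blocks and steps in $[-k,k]$, and suppose that $|S_k-S_{-k}|\le A\sqrt k$. Let $J$ count the pairs $(u,v)$ with equal positions such that $u$ and $v$ have height at most $k$ and lie in the first left trees of blocks with indices in $[-3k,-2k)$ and $(2k,3k]$ respectively. By the local central limit theorem, $\EE[J]\ge c_A$.

For the second moment, consider two such pairs. Let $i_1,i_2\le 2k$ be the distances from $u_1,u_2$ to the point where their paths to $s_0$ merge. Define $j_1,j_2$ likewise for $v_1,v_2$. The mean number of $(u_1,u_2)$ with given $(i_1,i_2)$ is at most $Ck^2$, whether or not they lie in the same tree. The two merging points are separated by at least $2k$ unconditioned steps. So both coincidences occur with probability at most
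\[
Ck^{-4}\sum_yp_{i_1+j_1}(y)p_{i_2+j_2}(y)\le Ck^{-4}(1+i_1+i_2+j_1+j_2)^{-4}.
\]
Summing gives $\EE[J^2]\le C\log k$, and hence $\PP[J>0]\ge c_A/\log k$.

This has two consequences. First, a union bound and Lemma~\ref{l:loop} give $\bar\theta(k)\ge c/\log k$. Second, suppose that $\theta(\infty)>0$. Choose $A$ with $\PP[|S_k-S_{-k}|>A\sqrt k]\le\theta(\infty)/2$ for all $k$. Since $J>0$ rules out $\GG_{3k}$, we get $\theta(k)-\theta(3k)\ge c/\log k$. This is not summable along the powers of $3$, a contradiction. So $\theta\to0$.

Next, if $\GG_k$ holds and $\GG_{k'}$ fails for some $k'>k$, there is an intersection between two sets with indices $-a\le0\le b$ and $\max(a,b)>k$. Replace $\GG_k$ by the larger event $\GG_{\lfloor\min(a,b,k)/2\rfloor}$ and apply~\eqref{e:bk}. The pairs with $\min(a,b)\le2k$ contribute at most
\begin{equation}\label{e:side}
C\sum_{z\le2k}\theta(\lfloor\min(z,k)/2\rfloor)\sum_{D>k}\bar\theta(D)D^{-2}\le C\bar\theta(k)^2 .
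\end{equation}
In particular $\theta(k)-\theta(2k)\le C\bar\theta(k)^2=o(\bar\theta(k))$, and Lemma~\ref{l:taub} applies.
\end{proof}

Let $q(k)$ be the probability that $0$ is a cut time of $[-k,k]$, with $q(0)=1$.

\begin{lemma}\label{l:cut}
The function $q$ is slowly varying, and $\inf q>0$ if $d\ge9$. For fixed $M$, with probability tending to $1$ some $x\in[1,k]$ is a cut time of $[x-Mk,x+Mk]$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the event that $(S_j)_{j\ge0}$ avoids $\bigcup_{i<0}B_i$. We claim that $\PP[\Omega]>0$. With positive probability, all the steps in $[-N,N]$ equal the same unit vector and $B_i\subset\{S_{i-1},S_i\}$ for $-N\le i<0$. Given this, the mean number of coincidences violating $\Omega$ is at most
\[
C\sup_{|x|\ge N}\sum_t(t+N)^2p_t(x)\le CN^{6-d}.
\]
This is less than $1$ for large $N$, which proves the claim.

Given the spine and the negative blocks, let $g_j$ be the conditional probability that $B_j$ meets $\bigcup_{-k\le i<0}B_i$. On $\Omega$ we have $g_j\le1-c$, because $B_j\subset\{S_j,S_{j+1}\}$ with probability at least $c$. By conditional independence, Jensen's inequality and Lemma~\ref{l:loop},
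\[
q(k)\ge\EE\Bigl[\exp\Bigl(-C\sum_{j=0}^kg_j\Bigr);\Omega\Bigr]\ge c\exp\Bigl(-C\sum_{D\le2k}\frac{\delta(D)}D\Bigr).
\]
This is bounded below if $d\ge9$, and it is $k^{-o(1)}$ if $d=8$. The argument for~\eqref{e:side} gives $q(k)-q(2k)\le C\delta(k)\bar q(k)$. So $q$ is slowly varying by Lemma~\ref{l:taub}.

The number of $x$ as in the statement has mean $kq(Mk)\sim kq(k)\to\infty$. Considering disjoint windows around them, we see that two points $x<y$ both qualify with probability at most $q(\lfloor(y-x-1)/2\rfloor)^2$. By Karamata's theorem, the second moment is at most $(1+o(1))k^2q(k)^2$. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:weak}}

Set $Y_w=R(-w,0)+R(0,w)$ and $\Lambda_L=Y_L-R(-L,L)\ge0$. Suppose that $x\in[-w,0)$ and $y\in(0,w]$ are cut times of $[-L,L]$, with $w\le L$. Then~\eqref{e:sub} gives
\begin{equation}\label{e:defect}
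\Lambda_L\le R(x,0)+R(0,y)\le Y_w .
\end{equation}

\emph{Step 1: powers of $2$.} In this step $k$ is a power of $2$. Let $m_2(k)=\|R(0,k)\|_2$. By~\eqref{e:sub},
\begin{equation}\label{e:var}
m_2(2k)^2\le2m_2(k)^2+2m(k)^2 .
\end{equation}
Call $k$ \emph{good} if $m(k')\le(k'/k)^{3/4}m(k)$ for all powers of two $k'\le k$. Since $m(k)\ge kq(k)=k^{1-o(1)}$, there are infinitely many good $k$. Iterating~\eqref{e:var} shows that $m_2(k)\le Cm(k)$ for good $k$.

Let $\epsilon$ be a negative power of $2$. By Lemma~\ref{l:cut}, \eqref{e:defect} holds with $L=k$ and $w=\epsilon k$ outside an event of probability $o(1)$. Using the Cauchy-Schwarz inequality on that event, we get for good $k$
\[
2m(k)-m(2k)=\EE[\Lambda_k]\le2m(\epsilon k)+o(m_2(k))\le(2\epsilon^{3/4}+o(1))\,m(k).
\]
So $m(2k)/m(k)\to2$ along good $k$. In particular, if $k$ is good and large, then $2k$ is good. Hence all large $k$ are good.

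Now~\eqref{e:var} shows that $\gamma=\limsup m_2(k)^2/m(k)^2$, which is finite, satisfies $\gamma\le(\gamma+1)/2$. So $\gamma=1$, and $R(0,k)/m(k)\to1$ in $L^2$ along the powers of $2$.

\emph{Step 2: general lengths.} Let $k$ be a power of $2$ and let $L\le2k$. Split $[0,L]$ into intervals of length $\epsilon k$ and intervals whose lengths are distinct smaller powers of $2$. The latter contribute at most $C\epsilon^{3/4}m(k)$ in $L^2$. Hence
\[
\|(R(0,L)-L\rho(k))_+\|_2=o(m(k)),
\]
uniformly in $L$. The same bound applies to $[L,2k]$, and $R(0,L)\ge R(0,2k)-R(L,2k)$. Therefore $\|R(0,L)-L\rho(k)\|_2=o(m(k))$ uniformly in $L\le 2k$. This proves the $L^2$ convergence and the slow variation of $\rho$.

\emph{Step 3: regularity.} Cut times are dense by Lemma~\ref{l:cut}. If $x$ is a cut time of $[0,L]$ and $0\le g\le x\le g'\le L$, then~\eqref{e:sub} gives
\[
R(0,L)-R(g,L)\le R(0,x)\le R(0,g').
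\]
So it suffices to apply Step 2 to a finite grid of points $g,g'$.

Finally, $\rho(k)\to\inf\rho$ by subadditivity, and $\rho\ge q$. This gives the last assertion. \qed

\medskip
We record a consequence. For $p=1,2$ and $D=j-i$,
\begin{equation}\label{e:bkR}
\EE[R(a,b)^p;\ (i,j)\text{ is a loop}]\le C\,m(b-a)^p\,\delta(D)D^{-2}.
\end{equation}
Indeed, split $[a,b]$ at those of the points $i$, $i+1$, $\lceil(i+j)/2\rceil$, $j$, $j+1$ that it contains. The pieces $[i,i+1]$ and $[j,j+1]$ have resistance at most $1$, and~\eqref{e:bk} applies to each of the others.

\section{The logarithmic correction in dimension eight}\label{s:log}

In this section $d=8$, and we put $\kappa=\frac16\sigma^4(4/\pi)^4$. The idea is that a loop of length $D$ has probability about $\kappa\theta(D)D^{-2}$. Half of these loops contribute to the decrease of $\theta$. On average, each loop removes half of the resistance that it covers. So $\theta$ and $\rho$ decay at the same relative rate, and this rate is proportional to $\theta$.

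\subsection{Conditioning on one loop}

\begin{lemma}\label{l:cond}
Given $\GG_w$, the mean of $|S_w-S_{-w}|^2$ is at most $Cw$. Given $\GG_w$, the mean resistance between $S_{-w}$ and $S_w$, in the trace of the spine segment $[-w,w]$ and its blocks other than block $0$, is at most $Cm(w)$.
\end{lemma}

\begin{proof}
Split $[-w,w]$ into a bounded number of single edges, the stretches $[2^l+1,2^{l+1}+1]\cap[0,w]$, and their mirror images. The $l$-th stretch is independent of $\GG_{2^l}\supset\GG_w$. So the $L^2$ norm of $|S_w-S_{-w}|\mathbf 1_{\GG_w}$ is at most
\[
C\sum_{2^l\le w}(2^l\theta(2^l))^{1/2}\le C(w\theta(w))^{1/2}.
\]
In the same way, the mean of the resistance times $\mathbf 1_{\GG_w}$ is at most $C\sum_{2^l\le w}m(2^l)\theta(2^l)\le Cm(w)\theta(w)$.
\end{proof}

Fix $M\geq 1$ and set $L=Mk$. A loop is \emph{long} if it has length at least $k$ and both ends in $[-L,L]$.

\begin{proposition}\label{p:one}
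Let $-L\le i<j\le L$ with $D=j-i\ge k$. In (1) and (2), one step between $s_i$ and $s_j$ may be replaced by a fixed vector $x\in\Z^8$; if none is replaced, read $x=0$. As $k\to\infty$, the following hold uniformly in $i$, $j$ and $x$.
\begin{enumerate}
\item We have
\[
e^{-4|x|^2/D}-o(1)\le\frac{\PP[B_i\cap B_j\ne\emptyset]}{\kappa\,\theta(k)D^{-2}}\le1+o(1).
\]
The same holds with $B_i^-$ in place of $B_i$ and $\kappa/2$ in place of $\kappa$.
\item The probability that $(i,j)$ is a loop and that there is another long loop is $o(\theta(k)k^{-2})$.
\item Fix $\epsilon>0$ and suppose that $i$ and $j$ are at distance at least $\epsilon k$ from $-L$, $0$ and $L$. If $[a,b]$ is one of $[-L,0]$, $[0,L]$, $[-L,L]$, then
\[
\EE[R(a,b)\mid(i,j)\text{ is a loop}]=\rho(k)\Bigl(b-a-\frac D2\,\mathbf 1\{a\le i,\ j<b\}+o(k)\Bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We let $k\to\infty$, then $\eta\to0$, then $\epsilon\to0$. Constants may depend on $M$. By~\eqref{e:first} and slow variation, first pairs with a height outside $[\epsilon k,k/\epsilon]$ have total probability at most $C\epsilon\theta(k)k^{-2}$. So we fix heights $h,h'$ in this range and set $t=D+h+h'$. In Steps 1 to 4, constants may also depend on $\epsilon$.

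\emph{Step 1: the enlarged tree.} By the many-to-one formula, an expected sum over the pairs $(u,v)$ of these heights in blocks $i$ and $j$ equals $\sigma^4$ times an expectation for the following tree. Two branches, of lengths $h$ and $h'$, join $s_i$ to $u$ and $s_j$ to $v$. Their inner vertices carry independent blocks. The vertices $u$ and $v$ carry independent branching random walks. The vertices $s_i$ and $s_j$ carry a further random number of such walks; this number is finite and its law does not depend on $k$. We call all these decorations blocks. For $B_i^-$, the factor is $\sigma^4/2$ and the argument is otherwise the same.

Let $\Gamma$ be the graph formed by $s_{-L},\dots,s_L$ and the two branches, with $u$ and $v$ identified. It has one cycle, of length $t$. Let $\CC$ be the event that $u$ and $v$ have the same position. If an event $\mathcal A$ does not involve the steps of some arc $I$ of the cycle of length at least $ck$, then
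\begin{equation}\label{e:bridge}
\PP[\mathcal A\cap\CC]\le Ck^{-4}\,\PP[\mathcal A].
\end{equation}
On $\CC$, relative positions outside the interior of $I$ can be computed along the tree $\Gamma\setminus I$, without using the steps of $I$.

Let $w=\lfloor\eta k\rfloor+1$. We write $\GG_w$ for the copy of this event around $u$ and $v$, as in Lemma~\ref{l:loop}. Let $\NN$ be the event that two blocks at distance at least $\eta k$ in $\Gamma$ have intersecting ranges.

\emph{Step 2: there is no second loop.} We claim that
\begin{equation}\label{e:second}
\PP[\CC\cap\GG_w\cap\NN]=o(k^{-4}\theta(k)).
\end{equation}
Take $y,z\in\Gamma$ at distance at least $\eta k$, and put
\[
w'=\bigl\lfloor\tfrac12\min(d_\Gamma(y,u),d_\Gamma(z,u),\eta k/2)\bigr\rfloor .
\]
The event $\GG_{w'}\supset\GG_w$ does not involve the blocks at $y$ and $z$, and it involves at most $\eta k/2$ steps. Choose an arc $I$ of the spine between $s_i$ and $s_j$, of length at least $k/4$, whose interior avoids $y$ and $z$. The path from $y$ to $z$ in $\Gamma\setminus I$ has at least $\eta k/2-1$ random steps that $\GG_{w'}$ does not involve.

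By~\eqref{e:bridge} and Lemma~\ref{l:loop}, the probability that $\CC\cap\GG_w$ holds and that the blocks at $y$ and $z$ intersect is at most $C_\eta k^{-4}\theta(w')\theta(k)k^{-2}$. By Karamata's theorem, the sum over $y,z$ is at most $C_\eta k^{-4}\theta(k)^2$.

For the blocks at $s_i$ and $s_j$, we apply this bound tree by tree, on the event that they have at most $N$ trees. By~\eqref{e:bridge}, the complement of that event contributes at most $Ck^{-4}\theta(k)$ times a probability that tends to $0$ as $N\to\infty$. This proves~\eqref{e:second}.

\emph{Step 3: proof of (1) and (2).} If $(u,v)$ is the first pair, then $\CC\cap\GG_w$ holds. Conversely, on $(\CC\cap\GG_w)\setminus\NN$, the pair $(u,v)$ is the first pair. Indeed, $\GG_w$ excludes an earlier coincidence between blocks within distance $w$ of $u$ and $v$. Any other earlier coincidence involves two blocks at distance at least $\min(w,D)\ge\eta k$ in $\Gamma$.

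Given $\GG_w$, the last $w$ steps of the two branches produce a displacement of even parity. Its mean square is $O(\eta k)$ by Lemma~\ref{l:cond}. The local central limit theorem then gives
\[
\PP[\CC\cap\GG_w]=\theta(k)\Bigl(2\Bigl(\frac4{\pi t}\Bigr)^4e^{-4|x|^2/t}+\bigl(O(\sqrt\eta)+o(1)\bigr)k^{-4}\Bigr)
\]
when $t$ has the admissible parity, and the probability is $0$ otherwise. Now multiply by $\sigma^4$, use~\eqref{e:second}, and sum over $h,h'$. Since $\int_0^\infty y(D+y)^{-4}dy=1/(6D^2)$, we obtain (1).

Suppose that $(i',j')$ is another long loop. A path in $\Gamma$ between the two blocks responsible for it either follows the spine from $s_{i'}$ to $s_{j'}$ or contains a whole branch. Its length is thus at least $\min(k,\epsilon k)$, and $\NN$ occurs. So (2) follows from~\eqref{e:second}.

\emph{Step 4: the resistance.} Let $\PP^*$ be the law of the enlarged tree given $\CC\cap\GG_w$. By Steps 2 and 3, it is within $o(1)$ in total variation of the law given that $(u,v)$ is the first pair.

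Let $\Gamma'\subset\Gamma$ consist of the spine segment $[a,b]$ and the branches attached to it. Cut $\Gamma'$ into arcs at those of $s_a,s_b,s_i,s_j,u$ that it contains. Each arc has length at least $\epsilon k$. Trim one step from each end of each arc, or $w+1$ steps if the end is $u=v$.

The trimmed arcs carry i.i.d.\ blocks and are independent of $\GG_w$. Apply~\eqref{e:bridge} with $I$ in another part of the cycle, together with Proposition~\ref{p:weak}. This shows that all the trimmed arcs are $(k,\eta)$-regular with $\PP^*$-probability tending to $1$. Assume this, and assume that $\NN$ fails.

On each trimmed arc, choose a cut time at distance between $2\eta k$ and $3\eta k$ from each end. The trace of the portion between these two cut times meets the rest of the trace only at its two endpoints. Its resistance is $\rho(k)$ times the length of the arc, up to $O(\eta m(k))$.

The rest of the trace falls into disjoint pieces, one around each endpoint of the arcs. Within each piece, the resistances between the chosen cut times (and $S_a$ or $S_b$, if present) are $O(\eta m(k))$ by regularity. The exception is the resistance across $u=v$. By Lemma~\ref{l:cond}, \eqref{e:bridge} and Markov's inequality, this one is $O(\sqrt\eta\, m(k))$ outside an event of $\PP^*$-probability $O(\sqrt\eta)+o(1)$.

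Shorting each piece gives a lower bound on $R(a,b)$. For the upper bound, send the unit current flow of $\Gamma'$ along the middle portions, and complete it inside each piece by flows of energy $O(\sqrt\eta\,m(k))$. Both bounds agree, up to $O(\eta^{1/4}m(k))$, with $\rho(k)$ times the resistance between $s_a$ and $s_b$ in $\Gamma'$. By the parallel law, the latter equals
\[
b-a-\frac{D^2}t\,\mathbf 1\{a\le i,\ j<b\}.
\]

\emph{Step 5: proof of (3).} By~\eqref{e:bkR} and (1), the ratio $R(a,b)/m(k)$ is bounded in $L^2$ given that $(i,j)$ is a loop. So we may take expectations in Step 4. By Step 3, the conditional law of $y=(h+h')/D$ converges to the density $6y(1+y)^{-4}$. Since $D^2/t=D/(1+y)$ and $\int_0^\infty6y(1+y)^{-5}dy=\frac12$, we obtain (3).
\end{proof}

\subsection{The non-intersection probability}

\begin{lemma}\label{l:thetasharp}
We have $\theta(k)\sim2/(\kappa\log k)$.
\end{lemma}

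\begin{proof}
Fix a large integer $M$. The symbol $O(1)$ will be uniform in $M$. By~\eqref{e:side}, up to an error $O(\theta(k)^2)$, the difference $\theta(k)-\theta(Mk)$ is the probability that $\GG_k$ holds and that $B^-_{-a}\cap B_b\ne\emptyset$ for some $a,b\in(2k,Mk]$.

Condition on the stretch $[-k,k]$, and replace it by the single step $x=S_k-S_{-k}$. We can then apply Proposition~\ref{p:one} with $D=a+b-2k+1$. By its part (2), the probability of the union over $a,b$ is the sum of the probabilities, up to $o(\theta(k))$. By its part (1), this sum is
\[
\frac\kappa2\,\theta(k)\sum_{a,b}D^{-2}\Bigl(1+O\Bigl(\frac{|x|^2}D\Bigr)+o(1)\Bigr).
\]
Here $\sum_{a,b} D^{-2}=\log M+O(1)$ and $\sum_{a,b} kD^{-3}=O(1)$. Also $\EE[|x|^2\mid\GG_k]\le Ck$ by Lemma~\ref{l:cond}. Thus, for large $k$,
\[
\theta(k)-\theta(Mk)=\Bigl(\frac\kappa2\log M+O(1)\Bigr)\theta(k)^2.
\]
Since $\theta(Mk)\sim\theta(k)$, this gives $\theta(Mk)^{-1}-\theta(k)^{-1}=\frac\kappa2\log M+O(1)$ for large $k$. Sum along the powers of $M$, use monotonicity, and let $M\to\infty$.
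\end{proof}

\subsection{Short loops}

From now on $k$, $M$ and $w$ are powers of $2$, and $L=Mk$.

\begin{lemma}\label{l:short}
For large $k$, we have $\EE[\Lambda_L;\ \text{there is no long loop}]\le Cm(k)\theta(k)$, where $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let $f(w)$ be the probability that every integer in $[1,w]$ is covered by a loop of length at most $w$. By Lemma~\ref{l:cut}, $f(w)\to0$. The corresponding events for intervals of length $w$ separated by gaps of length $2w$ are independent. By Lemma~\ref{l:loop}, the probability that a loop with length in $(w,4w]$ covers a point of $[1,4w]$ is at most $C\theta(w)$. Hence
\[
f(4w)\le C\theta(w)+f(w)^2.
\]
Since $\theta$ is slowly varying, it follows that $f(w)\le C\theta(w)$.

Let $W$ be the least $w\in[4,L]$ such that both $[-w,0)$ and $(0,w]$ contain a cut time of $[-L,L]$. If there is none, set $W=L$. By~\eqref{e:defect},
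\[
\Lambda_L\le Y_W\le8+\sum_{4\le w<L}Y_{2w}\mathbf 1\{W>w\}.
\]
We bound each term on the event that there is no long loop.

Let $w\le4k$. If $W>w$, there are two possibilities. Either a loop with length in $(w/4,k)$ covers a point of $[-w,w]$, or one of $[-w,0)$ and $(0,w]$ is covered by loops of length at most $w/4$. By~\eqref{e:bkR}, the first possibility contributes at most
\[
Cm(w)\sum_{w/4<D<k}(w+D)\theta(D)D^{-2}\le Cm(w)\theta(w)\log(8k/w).
\]
The second has probability at most $2f(w/4)^2$. By the Cauchy-Schwarz inequality, it contributes at most $Cm(w)\theta(w)$. By Potter's bounds, the sum over $w\le4k$ is at most $Cm(k)\theta(k)$.

Let $w\ge8k$. The event now has probability at most $2f(k)^{w/4k}$, and $\|Y_{2w}\|_2\le C(w/k)m(k)$. By the Cauchy-Schwarz inequality, the sum over these $w$ is at most $Cm(k)f(k)\le Cm(k)\theta(k)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:log}}

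Fix $M$. By Proposition~\ref{p:one}(2), \eqref{e:bkR} and the Cauchy-Schwarz inequality,
\[
\EE[\Lambda_L;\ \text{there is a long loop}]=\sum_{\substack{-L\le i<j\le L\\ j-i\ge k}}\EE[\Lambda_L;\ (i,j)\text{ is a loop}]+o(m(k)\theta(k)).
\]
By~\eqref{e:bkR}, the pairs with an end within $\epsilon k$ of $-L$, $0$ or $L$ contribute at most $C_M\epsilon\, m(k)\theta(k)$. For the other pairs, Proposition~\ref{p:one}(3) gives
\[
\EE[\Lambda_L\mid(i,j)\text{ is a loop}]=\rho(k)\Bigl(\frac{j-i}2\,\mathbf 1\{i<0\le j\}+o(k)\Bigr).
\]
Moreover, the sum of $1/(j-i)$ over $-L\le i<0\le j<L$ with $j-i\ge k$ is $2L\log2+O(k)$. Combining these facts with Proposition~\ref{p:one}(1) and Lemma~\ref{l:short}, we get
\[
2L\bigl(\rho(L)-\rho(2L)\bigr)=\EE[\Lambda_L]=\frac\kappa2\,\theta(k)\rho(k)\bigl(2L\log2+O(k)+o(k)\bigr),
\]
where the constant in $O(k)$ does not depend on $M$.

Both $\theta$ and $\rho$ are slowly varying, and $M$ is arbitrary. Taking $L=2^l$ and using Lemma~\ref{l:thetasharp}, we conclude that
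\[
1-\frac{\rho(2^{l+1})}{\rho(2^l)}\sim\frac{\kappa\log2}2\,\theta(2^l)\sim\frac1l .
\]
Hence $\rho(2^l)=l^{-1+o(1)}$. Slow variation extends this to $\rho(k)=(\log k)^{-1+o(1)}$ for all $k$. \qed

\section*{Glossary of notations}

\begin{center}
\begin{tabular}{ll}
$R_n$, $\pi_n$, $a_n$ & rescaled resistance, stationary law, time scale\\
$H_n$, $\bar X$ & bulk of $G_n$, last position of the walk in the bulk\\
$B_j$, $B_j^-$ & range of block $j$, range of its left part\\
$R(a,b)$, $m(k)$, $\rho(k)$ & resistance along the spine, its mean, $m(k)/k$\\
$\GG_k$, $\theta(k)$ & non-intersection event, its probability\\
$q(k)$ & probability of a cut time\\
$\Lambda_L$ & resistance lost by joining $[-L,0]$ and $[0,L]$
\end{tabular}
\end{center}

\end{document}
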